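\documentclass{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ti}{\textit}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

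\title{Quasiconformal Equivalence of Schramm--Loewner Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C. McMullen asked whether two independent samples of $\SLE_\kappa$ are almost surely quasiconformally equivalent. We prove that the answer is yes for $\SLE$ loops with $0<\kappa<4$, and that the two samples need not have the same parameter: there is a single Jordan curve of which almost every such loop is a quasiconformal image. For chordal traces we prove the corresponding statement for all sub-arcs that avoid the endpoints. The proof matches two Brownian driving functions by an induction on scales. Its main inputs are an exponential bound for clusters of near-touchings and a lower bound for the probability of a prescribed welding pattern.
\end{abstract}

\maketitle

\section{Introduction}

Two subsets of the Riemann sphere are quasiconformally equivalent if a quasiconformal homeomorphism of $\hat{\C}$ carries one onto the other. The curves equivalent to a circle are the quasi-circles. Informally, these are the Jordan curves that never come close to touching themselves. At the other extreme are curves on which every sub-arc has near-touchings of unbounded severity. A quasiconformal map between two such curves must pair off all of these near-touchings, respecting their order and the way they are nested.

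The Schramm--Loewner curves $\SLE_\kappa$ are the most prominent examples. For $0<\kappa<4$ they are simple, they bound H\"older domains \cite{RS}, and they have dimension $1+\kappa/8$ \cite{Bef}, but they are not quasi-arcs \cite{CLM}. C. McMullen asked whether two independent samples are almost surely quasiconformally equivalent. The question is recorded by K. Kinneberg \cite{Kin}, for whom it was a reason to study quasisymmetric invariants of boundaries of planar domains.

The closest earlier results are negative. S. Yearwood \cite{Yea} proved that for $4<\kappa<8$, no homeomorphism of the half-plane takes one $\SLE_\kappa$ trace to an independent one. J. Miller and Y. Tian \cite{MT} proved that independent Brownian spheres are not quasisymmetrically equivalent, and that the Brownian sphere has no nontrivial quasisymmetric automorphism. We will show that simple $\SLE$ curves behave in the opposite way. Let $\mu_\kappa$ be the $\SLE_\kappa$ loop measure on oriented Jordan curves in $\hat{\C}$, constructed by D. Zhan \cite{Zha}.

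\begin{theorem} \label{loops}
There is a Jordan curve $\Gamma$ such that, for every $0<\kappa<4$, $\mu_\kappa$-almost every loop is quasiconformally equivalent to $\Gamma$.

More precisely, let $\kappa,\kappa' \in (0,4)$. For $\mu_\kappa \times \mu_{\kappa'}$-almost every pair $(\gamma,\gamma')$, each orientation-preserving homeomorphism $\gamma \to \gamma'$ is a uniform limit of homeomorphisms $\gamma \to \gamma'$ that extend to quasiconformal maps of $\hat{\C}$.
\end{theorem}

\begin{theorem} \label{arcs}
Let $\gamma$ and $\gamma'$ be independent chordal $\SLE_\kappa$ and $\SLE_{\kappa'}$ traces in $\Hp$, where $\kappa,\kappa' \in (0,4)$. Almost surely, for every increasing homeomorphism $h \colon [a,b] \to [a',b']$ between compact intervals in $(0,\infty)$ and every $\e>0$, there are an increasing function $\theta$ with $|\theta-h|<\e$ and a quasiconformal map $f$ of $\hat{\C}$ such that $f \circ \gamma = \gamma' \circ \theta$ on $[a,b]$.
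\end{theorem}

For $\kappa<4$, this answers McMullen's question for loops, and for chordal traces away from their endpoints. We do not prove that the endpoints can be matched as well; see Section \ref{questions}. Theorem \ref{loops} also shows that no quasiconformal invariant can detect the value of $\kappa \in (0,4)$. For example, every $d \in (1,3/2)$ is the Hausdorff dimension of a quasiconformal image of $\Gamma$.

Up to constant factors, $\mu_{8/3}$ is the law of outer boundaries of Brownian loops \cite{Wer, Zha}, and $\mu_\kappa$ is the loop intensity of the whole-plane conformal loop ensemble for $\kappa>8/3$ \cite{ACSW}. We therefore have the following consequence.

\begin{corollary}
Almost surely, the outer boundary of a planar Brownian loop is quasiconformally equivalent to $\Gamma$. So is every loop of a whole-plane $\CLE_\kappa$ with $8/3<\kappa<4$.
\end{corollary}

We will work with the driving functions $W$ and $W'$ of the two curves. In Section \ref{chains} we introduce \ti{chains}, which are corresponding partitions of the two time axes, and \ti{dominoes}, which are chains with two intervals on each axis. We also define a set $\M_n$ of dominoes that can be ``matched for $n$ rounds." It depends on three parameters $\Lambda$, $B_0$, and $B$. With this terminology, the proofs have a deterministic half and a probabilistic half.

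\begin{theorem} \label{det}
Suppose that, for infinitely many $n$, all the dominoes of a periodic chain belong to $\M_n$. Then there is a quasisymmetric time change that follows the chain.
\end{theorem}

\begin{theorem} \label{prob}
Let $W$ and $W'$ be independent Brownian motions with variances $\kappa,\kappa' \in (0,4)$, and let $\e>0$. The parameters $2 \leq \Lambda \leq B_0 \leq B$ can be chosen so that, for every $n$, each fixed domino with ratios in $[1/\Lambda,\Lambda]$ belongs to $\M_n$ with probability at least $1-\e$.
\end{theorem}

The idea behind Theorem \ref{prob} is that a rare configuration on one curve can be matched with a much smaller copy on the other. Passing from scale $r$ to scale $r^K$ costs only bounded dilatation, and it multiplies the number of places where a copy might be found. The general plan of tracking conditional matching probabilities through a recursion, and of giving rare configurations many trials, is due to R. Basu and A. Sly \cite{BS} in the setting of random sequences.

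Two estimates are needed to carry this out for $\SLE$. In Section \ref{sparse}, we show that a cluster of near-touchings of size $N$ has probability at most $Ce^{-cN}$. This is the main place where $\kappa<4$ is used. In Section \ref{steer}, we show that every welding pattern of size $N$ has probability at least $e^{-CN}$. Section \ref{matching} combines these to prove Theorem \ref{prob}, and Section \ref{maps} deduces Theorems \ref{loops} and \ref{arcs}.

\section{Some definitions and background}

For an interval $I$, we write $|I|$ for its length, $\lambda I$ for the concentric interval of length $\lambda|I|$, and $\osc_I W$ for the oscillation of $W$ on $I$. Intervals that share only an endpoint are regarded as disjoint. The \ti{path} of $W$ on $I=[a,b]$ is the function $t \mapsto (W_{a+t|I|}-W_a)/\sqrt{|I|}$ on $[0,1]$. The symbols $\lesssim$ and $\approx$ denote inequality and equality up to constant factors.

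\subsection{The Loewner flow}

A continuous function $W$ drives the flow $g_{s,u}(z) = Z_u$, where
$$Z_u = z + \int_s^u \frac{2\,dv}{Z_v} - (W_u-W_s), \qquad z \in \C \setminus \{0\},$$
up to the time at which $Z$ reaches $0$; see \cite{Law}. We say that $W$ is \ti{simple} if its restriction to each compact interval generates a slit in $\Hp$. Every slit is generated by such a function, concatenations of simple functions are simple, and Brownian motion with variance $\kappa<4$ is almost surely simple \cite{RS}. All of our driving functions will be simple.

For $x>0$, let $X^{s,x}_u = g_{s,u}(x)$, and let $X^s_u = \lim_{x \downarrow 0} X^{s,x}_u$. We call these functions of $u$ \ti{trajectories}. They do not cross, and for $s<u$ the quantity $X^s_u$ is positive, continuous, and strictly decreasing in $s$. Define a measure on the times before $u$ by
$$\nu_u[a,b] = X^a_u-X^b_u.$$
This is the length, in the uniformizing coordinate at time $u$, of the right side of the arc traced during $[a,b]$. Replacing $W$ by $-W$ gives the same objects for the left side. We refer to these as the two \ti{signs}, and we write $\nu^\pm$ and $X^{s,\pm}$ when it is necessary to distinguish them. \ti{Unless stated otherwise, every condition and assertion applies to both signs.}

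The equation for $Z$ shows that every trajectory satisfies
\begin{equation} \label{height}
X_u - \osc_{[u,v]}W \leq X_v \leq X_u + 3\sqrt{v-u} + \osc_{[u,v]}W \qquad (u<v).
\end{equation}
It also gives $\partial_u \log \nu_u[a,b] = -2/(X^a_uX^b_u)$. Hence, for $a<b<c \leq u$,
\begin{equation} \label{mono}
\nu_u[b,c] \text{ decreases in } u, \qquad \nu_u[a,b]/\nu_u[b,c] \text{ increases in } u.
\end{equation}
Since $\int_b^u 2\,dv/X^b_v \leq X^b_u + \osc_{[b,u]}W$, the same formula shows that
\begin{equation} \label{lower}
\nu_u[a,b] \approx r \quad \text{if } \sqrt{u-a}+\osc_{[a,u]}W \lesssim r \text{ and } X^a \gtrsim r \text{ on } [b,u].
\end{equation}
Finally, the sum $Y=X^{a,+}+X^{a,-}$ has derivative at least $8/Y$, and the functions $X^{a,\pm} \pm W$ are increasing. Thus,
\begin{equation} \label{total}
X^{a,+}_b + X^{a,-}_b \geq \max\{4\sqrt{b-a},\, \osc_{[a,b]}W\}.
\end{equation}

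\begin{lemma} \label{koebe}
Suppose that $0<x<y$ and that $X^{s,y}_u \leq CX^{s,x}_u$ for $s \leq u \leq T$. Then $|g_{s,T}''(x)/g_{s,T}'(x)| \leq 4C/(y-x)$.
\end{lemma}

\begin{proof}
Let $X$, $Y$, and $Z$ be the solutions starting from $x$, $y$, and a complex point $z$ with $|z-x|<(y-x)/C$. As long as $|Z-X|<(Y-X)/C$, the point $Z$ lies in the disk with diameter $[0,Y]$, where $\operatorname{Re}(1/Z) \geq 1/Y$. So
$$\partial_u \log \frac{|Z-X|}{Y-X} = \frac{2}{X}\Big(\frac1Y - \operatorname{Re}\frac1Z\Big) \leq 0,$$
and the inequality persists. Thus $g_{s,T}$ is univalent on the disk of radius $(y-x)/C$ about $x$, and Koebe's estimate applies.
\end{proof}

If $W$ is a Brownian motion with variance $\kappa<4$, then $X^{s,x}/\sqrt\kappa$ is a Bessel process of dimension $2\beta$, where
$$\beta = \frac12+\frac2\kappa > 1.$$
From the standard facts about these processes \cite[Chapter XI]{RY}, we have
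\begin{equation} \label{bessel}
\Pb(X^0_\tau \leq x) \lesssim (x^2/\tau)^\beta, \qquad \sup_y \Pb(X^0_\tau \leq y \leq X^{0,x}_\tau) \lesssim x^2/\tau.
\end{equation}
The second estimate holds because the law of $X^{0,x}_\tau$ is a Poisson mixture in which the law of $X^0_\tau$ has weight $e^{-x^2/2\kappa\tau}$.

\subsection{Tame intervals}

An interval $J=[a,b]$ of length $r^2$ is \ti{$B$-tame} if
$$\osc_J W \leq Br, \qquad X^a_b \geq r/B, \qquad X^{a,xr}_u \geq x^2r/B \quad \text{for } 0<x \leq 1,\ u \in J.$$
In the Brownian case, $X^{0,x}$ reaches $x^2$ with probability $x^{2\beta-2}$. By the Borel--Cantelli lemma, a fixed interval is almost surely $B$-tame for some $B$. A sequence of consecutive intervals is $B$-tame if each of them is $B$-tame and adjacent lengths have ratio at most $B$.

\begin{lemma} \label{tame}
Let $I=[a,b]$ have length $r^2$.
\begin{enumerate}[\upshape (i)]
\item Suppose that $\osc_I W \leq Br$, that $I$ begins with a $B$-tame interval $J$ with $|J| \geq |I|/B$, and that $X^a \geq r/B$ on $I \setminus J$. Then $I$ is tame, with constant depending only on $B$.
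\item Suppose that $I$ is the union of a $B$-tame sequence of $k$ intervals. A trajectory that has height $\gtrsim r$ at a division point stays $\gtrsim r$ until time $b$. Moreover, $I$ is tame, and $\nu_u(J) \approx r$ for each interval $J$ of the sequence and each $u \in [\max J,b]$. The constants depend only on $B$, $k$, and the constant in the hypothesis.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the tameness of $J$ on $J$, and the inequality $X^{a,xr} \geq X^a$ afterward. The first claim in (ii) follows by crossing one interval at a time. The others then follow from (i) and \eqref{lower}.
\end{proof}

\subsection{Loops and removability} \label{loopfacts}

We need the following description of $\mu_\kappa$ from \cite[Theorem 1.1 and Section 4]{Zha}. Almost every loop $\gamma$ carries a finite Minkowski content measure $m_\gamma$, by which it can be parametrized. The measure $\mu_\kappa(d\gamma)\,m_\gamma(dx)$ is the integral over $x \in \C$ of $\sigma$-finite measures on loops rooted at $x$. Under a rooted measure, given the loop up to a positive stopping time that precedes its return to $x$, the remainder is a chordal $\SLE_\kappa$ toward $x$ in the complement of the initial arc.

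For $\kappa<4$, a stopped chordal trace has area zero and lies in the boundary of a H\"older domain \cite{RS}. It is therefore removable for continuous $W^{1,2}$ functions \cite{JS}. Multiplying by cut-off functions shows that this is a local property. Hence a homeomorphism of an open set that is quasiconformal off an $\SLE_\kappa$ trace, or off an $\SLE_\kappa$ loop, is quasiconformal.

\section{Chains and quasisymmetric time changes} \label{chains}

Fix two driving functions $W$ and $W'$. Primes will mark the objects associated with $W'$. A \ti{chain} is a sequence of pairs $(J_j,J_j')$, where the $J_j$ are consecutive time intervals for $W$ and the $J_j'$ are consecutive time intervals for $W'$. It is $B$-tame if both sequences are. A \ti{domino} is a chain of two pairs, and its \ti{ratios} are $|J_1|/|J_2|$ and $|J_1'|/|J_2'|$.

\begin{definition}
A \ti{$B$-expansion} of a pair $(I,I')=([a,b],[a',b'])$ is a finite $B$-tame chain, with at least two pairs, that partitions $I$ and $I'$ and has the following property. If $p_j = \nu_b(J_j)/\nu_b(I)$ and $p_j' = \nu'_{b'}(J_j')/\nu'_{b'}(I')$, then $p_j/p_{j+1}$, $p_j'/p_{j+1}'$, and $p_j/p_j'$ lie in $[1/B,B]$, and the first and last of the $p_j$ and of the $p_j'$ are at least $1/B$.
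\end{definition}

The number of pairs in an expansion is not bounded in terms of $B$. This is what allows complicated configurations to be matched. Note that if $I$ is $B$-tame, then the first and last intervals have length $\gtrsim |I|$, because $\nu_b(J) \lesssim \sqrt{|J|}$. So every $J_j$ has length at most $(1-c)|I|$, where $c=c(B)>0$.

Set $m=600$. The \ti{subdivision} of a pair is the chain obtained by cutting both intervals into $m$ equal parts.

\begin{definition} \label{Mn}
Fix $2 \leq \Lambda \leq B_0 \leq B$. A domino belongs to $\M_0$ if its ratios lie in $[1/\Lambda,\Lambda]$ and its four intervals, as well as all intervals in their subdivisions, are $B_0$-tame. Given $\M_n$, we make the following definitions.
\begin{enumerate}[(i)]
\item The \ti{anchor} of a pair is pair number $200$ of its subdivision if all the dominoes among pairs $150,\ldots,250$ belong to $\M_n$. Otherwise, it is pair number $400$.
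\item A finite $B$-tame chain is \ti{$k$-linked} if one can mark some of its interior pairs, no two adjacent, so that every domino of two unmarked pairs belongs to $\M_n$. If $k \geq 1$, we also require each marked pair to have a $B$-expansion which, together with the two neighbors of that pair, forms a $(k-1)$-linked chain.
\item A domino belongs to $\M_{n+1}$ if it belongs to $\M_0$ and has a \ti{filling}. This is an $n$-linked chain of at most $B$ pairs that begins and ends with the two anchors. On each axis, its intervals must be at most half as long as the longer interval of the domino.
\end{enumerate}
\end{definition}

In (iii), including the expansions used there, we only allow endpoints that are rational affine combinations of the endpoints in the domino. Then membership in $\M_n$ is a Borel condition on the two ratios and the four paths. It is symmetric in $W$ and $W'$. Since an anchor depends only on its own pair, the fillings of consecutive dominoes fit together.

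We call $W$ \ti{periodic} if there is an increasing affine bijection $\alpha$ of its open time interval, with no fixed point and with slope $\lambda$ say, such that $W \circ \alpha - \sqrt\lambda\,W$ is constant. A chain is periodic if it covers both time intervals and is shifted onto itself by $(\alpha,\alpha')$. An increasing homeomorphism $\theta$ between the time intervals \ti{follows} such a chain if $\theta \circ \alpha = \alpha' \circ \theta$ and $\theta(J) \cap J' \neq \emptyset$ for every pair $(J,J')$.

Finally, $\theta$ is a \ti{quasisymmetric time change} if, for each compact interval $U$ and all $T>\max U$ and $T'>\max\theta(U)$, there is $C$ such that
$$\nu'_{T'}(\theta E) \leq C\nu'_{T'}(\theta F) \quad \text{for adjacent intervals } E,F \subset U \text{ with } \nu_T(E)=\nu_T(F).$$
Changing $T$ multiplies $\nu_T$ by a positive continuous density on $U$, so the choice of $T$ and $T'$ does not matter.

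\begin{proof}[\textbf{Proof of Theorem \ref{det}}]
Fix $U$, and fix $T$ and $T'$ far to the right of it. We consider only intervals in a fixed compact range. Constants may depend on this range, on $B$, and on the given chain $\cP_0$, but not on $n$.

\smallskip
\ti{Step 1: a sequence of chains.} Suppose that all dominoes of $\cP_0$ belong to $\M_n$, and call them \ti{live}. We perform $n$ rounds, making all choices periodically. In round $i$, the live dominoes belong to $\M_{n-i+1}$. First, subdivide every pair that lies in a live domino, and replace the stretch between the anchors of each live domino by its filling. Then expand the marked pairs, then the marked pairs of those expansions, and so on, $n-i$ times. The dominoes of unmarked pairs in the expanded fillings belong to $\M_{n-i}$, and these become the live dominoes.

This produces chains $\cP_0,\cP_1,\ldots$, each obtained from the previous one by a filling step or an expansion step. They are all $mB$-tame. Indeed, when a pair next to a non-live domino is subdivided, its outermost piece on that side is never changed again. Every pair of each chain contains a pair of the next. In a filling step, an old interval meets boundedly many new ones.

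The mesh of the last chain tends to zero as $n \to \infty$. To see this, note that the fillings in round $i$ have mesh $\lesssim 2^{-i}$, so the pairs that are still marked at the end of that round have length $\lesssim 2^{-i}(1-c)^{n-i}$. Every interval that is left out of the later rounds lies in such a pair or in one of its neighbors.

\smallskip
\ti{Step 2: distortion.} We claim that if $J=[a,b]$ is an interval in one of the chains, and at least five intervals of that chain lie between $J$ and $u \leq T$, then
\begin{equation} \label{shield}
X^a_u \lesssim X^b_u.
\end{equation}
Let $\cP_k$ be the first chain with five whole intervals between $J$ and $u$. As $J$ meets at most two intervals $Q=[q_1,q_2]$ of $\cP_k$, it suffices to show that $\nu_u(Q) \lesssim X^{q_2}_u$ for each of them. If $k=0$, or if $\cP_k$ comes from a filling step, then boundedly many intervals separate $Q$ from $u$, and Lemma \ref{tame} applies.

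Otherwise, let $I \supset Q$ be the interval of $\cP_{k-1}$. If $u \in I$, let $\tilde Q$ be the interval after $Q$. By \eqref{mono} and the definition of an expansion, $\nu_u(Q) \leq B\nu_u(\tilde Q) \leq BX^{q_2}_u$. If $u \notin I$, then $[q_2,u]$ contains the first or last piece of some interval of $\cP_{k-1}$, where an unexpanded interval counts as its own first piece. That piece has measure $\gtrsim \sqrt{|I|}$ until the end of its interval. Only boundedly many intervals of $\cP_{k-1}$ lie between $I$ and $u$, so Lemma \ref{tame} gives $X^{q_2}_u \gtrsim \sqrt{|I|} \gtrsim \nu_u(Q)$. This proves \eqref{shield}.

Now let $I=[a,b]$ be an interval in one of the chains, and let $a_3<a_2<a_1<a$ be the preceding division points. Let $x = c\sqrt{|I|}$, with $c$ a small constant, and let $y=X^{a_3}_b$. Then $X^{b,y}_u \lesssim X^{b,x}_u$ for $b \leq u \leq T$. This follows from tameness during the next five intervals, and from \eqref{shield} afterward. By Lemma \ref{koebe}, the derivative of $g_{b,T}$ is constant, up to a bounded factor, on $[x,X^{a_2}_b]$.

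This has two consequences. First, $\nu_T[a_2,a_1] \approx \nu_T[a_1,a]$, so adjacent intervals of any of the chains have comparable $\nu_T$-measure. Second, in an expansion of $I$ we have $\nu_T(J_j) \approx p_j\nu_T(I)$. (For the last interval, use the first consequence.) The same statements hold for $W'$. Thus, for either kind of step,
\begin{equation} \label{density}
\begin{gathered}
\nu'_{T'}(J')/\nu_T(J) \text{ is constant, up to a bounded factor, over the pairs} \\
\text{of } \cP_k \text{ that meet any 30 consecutive pairs of } \cP_{k-1}.
\end{gathered}
\end{equation}

\smallskip
\ti{Step 3: the limit.} Let $\theta_n$ map each interval of the last chain affinely onto its partner. It follows every $\cP_k$. Let $E$ and $F$ be short adjacent intervals with $\nu_T(E) \leq c_0\nu_T(F)$, where $c_0$ is a small constant. For large $n$, there is a first $k \geq 1$ such that $F$ meets at least $20$ intervals of $\cP_k$. As $F$ meets fewer than $20$ intervals of $\cP_{k-1}$ and $c_0$ is small, $E$ meets at most two of them.

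The intervals of $\cP_k$ that meet $E$, together with their neighbors, have total measure $\lesssim \nu_T(F)$, and their partners cover $\theta_n(E)$. The intervals that meet $F$, except for two at each end, have total measure $\gtrsim \nu_T(F)$, and their partners lie in $\theta_n(F)$. So \eqref{density} gives
$$\nu'_{T'}(\theta_nE) \leq C\nu'_{T'}(\theta_nF).$$
By Helly's theorem, a subsequence of the $\theta_n$ converges pointwise to a monotone function $\theta$ that satisfies the same inequality. This inequality rules out jumps. It also shows that an interval on which $\theta$ is constant would spread to the whole axis, which is impossible. So $\theta$ is a homeomorphism that follows $\cP_0$. To treat the case $\nu_T(E)=\nu_T(F)$, cut $E$ into $\lceil 1/c_0 \rceil$ pieces and add them to $F$ one at a time.
\end{proof}

\section{Sparsity of near-touchings} \label{sparse}

In this section, $W$ is a two-sided Brownian motion with variance $\kappa<4$, and constants depend only on $\kappa$ unless indicated. A \ti{site} is a dyadic subinterval of $[0,1]$. We make the sites into a graph by joining each one to its parent and to the sites of equal length that touch it. An \ti{animal} is a finite set of sites that contains $[0,1]$ and is connected under steps of graph distance at most $100$. There are at most $C^N$ animals with $N$ sites. For a site $v$, let
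$$\omega(v) = 1+|v|^{-1/2}\osc_{31v}W.$$

\begin{lemma} \label{gauss}
With probability at least $1-e^{-N}$, every subset $\mathcal{Q}$ of an animal with $N$ sites has $\sum_{v \in \mathcal{Q}} \omega(v) \lesssim \sqrt{N \cdot \#\mathcal{Q}}$.
\end{lemma}

\begin{proof}
The sum has mean $\lesssim \#\mathcal{Q}$. Its Lipschitz constant for the Cameron--Martin norm is at most a constant times $\|\sum_{\mathcal{Q}} |v|^{-1/2}1_{31v}\|_{L^2}$. This norm is $\lesssim \sqrt{\#\mathcal{Q}}$, since the inner products of one term with the terms of all longer sites are bounded by a geometric series. By Gaussian concentration, the sum exceeds $t\sqrt{N \cdot \#\mathcal{Q}}$ with probability at most $e^{-ct^2N}$ when $t$ is large. Now sum over the animals and their subsets.
\end{proof}

A near-touching involves two times, and it is seen differently at each of them. For sites $I=[a,b] \subset J$, let $[I,J]$ denote the vertical path of all sites $v$ with $I \subset v \subset J$. We call $J$ its top. We say that $[I,J]$ is
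\begin{itemize}
\item a \ti{dip} if, for one of the signs, $X^{u-|J|}_u \leq \sqrt{|I|}$ for some $u \in I$;
\item a \ti{pinch} if, for one of the signs, $X^a_u \geq 4X^b_u$ for some $u \leq 1$ with $|J| \leq u-b \leq 2|J|$.
\end{itemize}
A \ti{defect} is a dip or a pinch. Informally, at a dip the curve comes close to its past, and at a pinch the curve is approached by its future.

\begin{prop} \label{peierls}
There are $L_0$ and $\delta,c>0$ with the following property. The probability that some animal has at least $N$ sites, all but a fraction $\delta$ of which are within distance $100$ of a defect with at least $L_0$ sites, is at most $Ce^{-cN}$.
\end{prop}

The proof is a union bound. Each level of a vertical path offers two choices of position. By \eqref{bessel}, a level of a dip costs $2^{-\beta}$, while a level of a pinch costs only $2^{-1}$. We must therefore show that a definite proportion of the levels pay the higher price.

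\begin{proof}
Let $\ell$ be a large integer, let $L_1=\ell^4$ and $L_0=L_1^2$, and let $\delta$ be small depending on $\ell$. Implicit constants do not depend on $\ell$. Suppose that such an animal exists. It suffices to treat the case where it has exactly $N$ sites.

\smallskip
\ti{Step 1: reduction to a few long paths.} Choose a long defect near each non-exceptional site of the animal, and let $\cS$ be the union of these defects. It is a forest under the parent relation. In each of its trees, take a longest descending path from the root, and keep attaching descending paths with at least $L_1$ new sites for as long as possible. Call the resulting set $\cS_0$.

Every site of $\cS$ is within distance $L_1$ of $\cS_0$, so $\#\cS_0 \geq c(\ell)N$. The forest $\cS_0$ has at most $\#\cS_0/L_0$ trees and at most $\#\cS_0/L_1$ leaves. It contains each chosen defect, except for fewer than $L_1$ sites at the bottom. Take a minimal cover of each unbranched stretch of $\cS_0$ by defects. Such a cover has overlap at most two, so this writes $\cS_0$ as a union of $\lesssim \#\cS_0/L_1$ sub-paths of defects. Using the connectivity of the animal, we can join its exceptional sites, the trees of $\cS_0$, and $[0,1]$ into a connected set by adding $\lesssim L_1(\#\cS_0/L_0+\delta N) \lesssim \#\cS_0/L_1$ sites.

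Next, consider each pinch $[I,J]$ that was used in the cover, with $I=[a,b]$ and with time $u$. Let $\hat Q$ be a site of length $|J|/2$ containing $u$, and let $Q$ be a largest site with $u \in Q \subset \hat Q$ and $2\sqrt{|Q|} \leq X^a_u$. If $Q \neq \hat Q$, then $X^b_u \leq \sqrt{|Q|}$, so $[Q,\hat Q]$ is a dip. We call $[Q,\hat Q]$ the \ti{source} of the pinch, and we add it to our set, along with boundedly many sites that join $\hat Q$ to $J$.

At the left endpoint of $Q$, the interval $[X^b,X^a]$ has length greater than $\sqrt{|Q|}$ by \eqref{mono}, and $X^a \lesssim \omega(Q)\sqrt{|Q|}$ by \eqref{height}. So it contains a point $j\sqrt{|Q|}$, where $j$ is an integer with $1 \leq j \lesssim \omega(Q)$. The trajectory through this point, followed backward in time, reaches $0$ during $I$. We call it a \ti{tracked} trajectory.

We now have a connected set $\cB \ni [0,1]$ that is a union of $n \lesssim \#\cB/L_1$ vertical paths. Each is a single site or part of a defect. Let $\cT$ consist of $\cB$ and all its ancestors. This is a tree with at most $n$ leaves, and we may assume that the estimate of Lemma \ref{gauss} holds for it.

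A \ti{node} is a maximal row of touching sites of equal length in $\cT$. The nodes form a tree, say with $N'$ vertices. Every node contains a site of $\cB$, because a path in $\cB$ from below the node to $[0,1]$ must pass through it. A node with $k$ sites contains at least $(k-2)/2$ pairs of siblings, and $\cT$ has fewer than $n$ such pairs. Consequently,
\begin{equation} \label{nodes}
\text{any } q \text{ nodes contain at most } 2q+2n \text{ sites in total.}
\end{equation}
In particular, $N' \approx \#\cT$ and $n \lesssim N'/\ell^4$.

Cut the tree of nodes at its branchings and at the ends of the $n$ paths. This gives $\lesssim n$ unbranched \ti{runs} of nodes, and each $Q$ lies in the bottom node of a run. Assign each run to one of the paths that passes through all of its nodes, giving preference to the sources.

\smallskip
\ti{Step 2: the event attached to a run.} Let $R$ be a run, or a sub-run, with $k$ nodes. Suppose that its bottom node consists of sites of length $\rho$, and let $[e,f]$ be the $\rho$-neighborhood of that node. Set
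$$\tau = 2^{k-4}\rho, \qquad H = C\sum_v \lceil \omega(v) \rceil,$$
where the sum is over the bottom node. The constant $C \geq 4$ is chosen so that $f-e \leq H\rho$ and so that $X^e_f$ and $\osc_{[e,f]}W$ are at most $H\sqrt\rho/4$.

Call $R$ \ti{short} if $\tau<H\rho$. Otherwise, its \ti{zones} are $[e-\tau,e]$ and $[f,f+\tau]$. The zones lie within a quarter of a site length of the top node, and at least one site length away from the bottom node. It follows that disjoint runs have disjoint zones. Call $R$ \ti{deep} if it is short or if, for one of the signs,
\begin{equation} \label{deep}
X^{e-\tau}_e \leq H\sqrt\rho.
\end{equation}
A run with one node is short, and a run assigned to a dip is deep by \eqref{height}. If $R$ is assigned to a pinch and is not short, then the tracked trajectory of that pinch begins to the right of $f+\tau$. It survives backward to time $f$, where its height is at most $X^e_f \leq H\sqrt\rho$.

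\smallskip
\ti{Step 3: many nodes are deep.} Divide each run that is not deep into pieces of $\ell$ nodes and a remainder. Let $\Delta$ be the total number of nodes in deep runs and deep pieces.

Consider a piece that is not deep, and let $u$ be the time of its pinch. We claim that $X^{e-\tau}_u \geq 2X^e_u$. If not, then $\nu_u[e-\tau,e] \leq X^e_u \leq \frac43\nu_u[e,f]$, because $X^e_u \geq 4X^f_u$. By \eqref{mono}, the same inequality between these measures holds at time $f$. Then $X^{e-\tau}_f \leq \frac73X^e_f$, and \eqref{height} gives \eqref{deep}, a contradiction.

Let $v$ be the largest site of the source with $2\sqrt{|v|} \leq X^{e-\tau}_u$. As in Step 1, at the left endpoint of $v$ the interval $[X^e,X^{e-\tau}]$ has length at least $\sqrt{|v|}$ and height $\lesssim \omega(v)\sqrt{|v|}$. For a given sign, different pieces give disjoint intervals. So each $v$ arises from $\lesssim \omega(v)$ pieces. By \eqref{nodes}, the sources contain at most $2\Delta+2n$ sites. Lemma \ref{gauss} now shows that
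$$N' \lesssim \Delta + \ell\sqrt{(\Delta+n)N'} + \ell n.$$
As $n \lesssim N'/\ell^4$, we conclude that $N' \lesssim \ell^2\Delta$ when $\ell$ is large. We now cut the deep pieces out of their runs and regard them as runs, without cutting the stretches between them. The resulting number $r$ of runs satisfies $r \leq Cn+2\Delta/\ell \leq 3\Delta/\ell$.

\smallskip
\ti{Step 4: the union bound.} For fixed $N'$, $\Delta$, and $r$, we record the following data:
\begin{itemize}
\item the length and the top and bottom nodes of each run, whether it is deep, and the relevant sign;
\item the numbers $\lceil \omega(v) \rceil$ for the sites in the bottom nodes;
\item the set of starting points and signs of the tracked trajectories;
\item for each run that is not deep, the number of tracked trajectories of its sign that are alive at $f+\tau$ but die before reaching $f$, going backward.
\end{itemize}

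By \eqref{nodes}, the top and bottom nodes contain $\lesssim r$ sites in total. Given a bottom node, the top nodes directly beneath it are described by a subset of its children. Given a top node with $q$ sites, the bottom node of a run of length $k$ can begin in at most $q2^k$ places. The remaining data amount to $\lesssim r$ integers with sum $\lesssim N'$, and to a subset of size $\lesssim r$ of a set of size $\lesssim N'$. (We may increase $r$ to $\lceil 3\Delta/\ell \rceil$, so that $n \leq r$.) Hence there are at most $2^{N'}(CN'/r)^{Cr}$ possibilities. Also, the product of the numbers $H$ over the runs is at most $(CN'/r)^{Cr}$.

Fix the data and expose the increments of $W$ from right to left. For a deep run of length $k$ that is not short, \eqref{deep} depends only on its left zone, and it has probability $\lesssim H^{2\beta}2^{-\beta k}$ by \eqref{bessel}. For a short run this bound is trivially valid. For any other run, the data and the increments to the right of $f+\tau$ determine the height $y$ at time $f+\tau$ of the lowest tracked trajectory that is to survive to time $f$. By Step 2, we must have
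$$X^f_{f+\tau} \leq y \leq X^{f,H\sqrt\rho}_{f+\tau},$$
and this has conditional probability $\lesssim H^22^{-k}$. Multiplying these bounds and summing over the data gives at most
$$(CN'/r)^{Cr}\,2^{-(\beta-1)\Delta} \leq (C\ell^3)^{C\Delta/\ell}\,2^{-(\beta-1)\Delta} \leq 2^{-(\beta-1)\Delta/2},$$
provided that $\ell$ is large. It remains to sum over $r \leq N' \lesssim \ell^2\Delta$ and $\Delta \geq c(\ell)N$.
\end{proof}

Given $L \geq L_0$ and $M$, we call a site $S$ \ti{clean} if $\omega(S) \leq M$ and no defect with at least $L$ sites contains a site $v \subset 31S$ with $2^{-20}|S| \leq |v| \leq |S|$.

\begin{lemma} \label{clean}
There is $A=A(L,M)$ with the following property. Let $S$ be clean, with $31S \subset [0,1]$, and let $E,F \subset 9S$ be intervals of length at least $2^{-20}|S|$. If $\max(E \cup F) \leq u \leq 1$, then $\nu_u(E) \leq A\nu_u(F)$. If also $u \in 9S$, then $A^{-1}\sqrt{|S|} \leq \nu_u(E) \leq A\sqrt{|S|}$.
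\end{lemma}

\begin{proof}
As there is no long dip, $X^s_u \gtrsim \sqrt{|S|}$ for $s,u \in 13S$ with $u-s \geq 2^{-20}|S|$. By \eqref{lower}, both assertions hold up to the time $u_0=\max 13S$, even for intervals in $11S$. As there is no long pinch, each site $[a,b] \subset 11S$ of length $2^{-L}|S|$ has $X^a_u<4X^b_u$ for $u_0 \leq u \leq 1$. So the trajectories from the two ends of $11S$ have bounded ratio after $u_0$. By Lemma \ref{koebe}, the map $g_{u_0,u}$ has bounded distortion on $\{X^s_{u_0} : s \in 9S\}$.
\end{proof}

\section{Prescribing a welding pattern} \label{steer}

We now show that Brownian motion produces any given pattern of lengths on the two sides of its curve, at a bounded cost per step. The construction leaves room for short intervals on which the path is almost unconstrained. Fix $C_1 \geq 8$, and call an interval $I$ \ti{calm} if $\osc_IW \leq C_1\sqrt{|I|}$.

\begin{lemma} \label{control}
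Let $W$ be a Brownian motion with variance $\kappa<4$, and let $A \geq 1$. There are $0<c<1$ and a finite set $\cR \subset (0,\infty)$, depending only on $\kappa$, $A$, and $C_1$, with the following property. Let $p_1^\pm,\ldots,p_N^\pm$ be positive numbers with
$$\textstyle \sum_j (p_j^++p_j^-)=1, \qquad 1/A \leq p_j^\pm/p_{j+1}^\pm \leq A, \qquad p_1^\pm,\,p_N^\pm \geq 1/A.$$
Then there is a rule for choosing consecutive rational intervals $I_N,G_N,\ldots,I_1,G_1$ in $[1/2,1]$, from right to left beginning at $1$, and sets of paths $\mathcal{G}_j$ of probability at least $c$. The choice of $I_j$, $G_j$, and $\mathcal{G}_j$ depends only on the increments of $W$ between $I_j$ and $1$. Step $j$ succeeds, and the rule continues, if $I_j$ is calm and the path on $G_j$ lies in $\mathcal{G}_j$. If all steps succeed and $I_0$ is the rest of $[0,1]$, then
\begin{enumerate}[\upshape (i)]
\item $p_j^\pm/2 \leq \nu_1^\pm(G_j \cup I_j) \leq 2Ap_j^\pm$ for each $j$;
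\item $X^0_u \geq c$ for $\max G_1 \leq u \leq 1$, and $W$ has oscillation at most $1$ on $[0,1] \setminus I_0$;
\item $|I_0|$, $|I_N|$, and all ratios of lengths of adjacent intervals belong to $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lay out consecutive intervals $E_N^\pm,\ldots,E_1^\pm$ in $[0,\infty)$, beginning at $0$, with lengths $p_j^\pm$ and midpoints $m_j^\pm$. As $t$ decreases from $1$, the map $f=g_{t,1}^{-1}$ welds $[0,X_1^{t,+}]$ to $[-X_1^{t,-},0]$, and it is univalent on the complement of these two intervals in $\C$. Step $j$ will advance the welded part to about three quarters of the way along $E_j^+$ and $-E_j^-$. The \ti{state} before step $j$ is the pair of maps
$$\phi^\pm(z) = \sigma_j^{-1}f\big(\pm(m_j^\pm+p_j^\pm z/2)\big), \qquad z \in \D,$$
where $\sigma_j$ is a suitable power of two. These maps are univalent, and $\pm\phi^\pm$ is positive and increasing on $(-1,1)$. We will maintain the bounds
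\begin{equation} \label{state}
|\phi^\pm(0)| \leq C_2, \qquad 1/C_2 \leq |(\phi^\pm)'(0)| \leq C_2,
\end{equation}
where $C_2$ depends only on $A$. They hold initially with $\sigma_N=1$. The pairs with all of these properties form a compact set.

Given such a pair, weld $\phi^+(x)$ to $\phi^-(x)$ for $|x| \leq 1/2$, and weld $[0,\phi^+(-1/2)]$ linearly to $[\phi^-(-1/2),0]$, with $0$ as the tip. This identification is bi-Lipschitz, so by the measurable Riemann mapping theorem it is the welding of a slit. Let $w$ be the driving function of that slit, defined on $[0,t]$ say, and let $h=g_{0,t}^{-1}$ be the associated map. Set $F^\pm = h \circ \phi^\pm$.

The map $F^+$ on the upper half of $\{|z|<1/2\}$ and the map $F^-$ on the lower half join to form a single univalent map of this disk. By Koebe's theorem, with $z_\pm=\pm i/4$,
\begin{equation} \label{forget}
|F^+(z_+)-F^-(z_-)| + \max_\pm|(F^\pm)'(z_\pm)| < C_0\min_\pm|(F^\pm)'(z_\pm)|.
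\end{equation}
Here $C_0$ is an absolute constant. In particular, it does not depend on $C_2$, and this is why errors will not accumulate.

Inequality \eqref{forget} is stable under small changes of the state, of $t$, and of $w$ in the uniform norm. The welded lengths $X_t^{0,\pm}$ are continuous under such changes as well. Upper semi-continuity follows from $X^0_t=\inf_x X^{0,x}_t$. For lower semi-continuity, fix a small $s>0$. The integral $\int_0^s 2\,du/X^0_u$ is uniformly bounded, so the perturbed trajectory reaches a height $\gtrsim s$ by time $s$. From then on, it depends continuously on the data. So the lower limit is at least $X^s_t$, which tends to $X^0_t$ as $s \to 0$.

By compactness, there are a finite list of driving functions and a tolerance $\e_1>0$ with the following property. Each state has a function $w$ in the list such that every $\e_1$-perturbation of $w$ satisfies \eqref{forget}, has $|(F^\pm)'(z_\pm)| \approx 1$, and welds up to points $\phi^\pm(x_\pm)$ with $0.4<x_\pm<0.6$.

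Fix a small power of two $\e_0$. At step $j$, select $w$, with duration $t$, according to the state. Let $|I_j|=\e_0\sigma_j^2$. Choose $G_j$ so that its left endpoint is an integer multiple of $\e_0\sigma_j^2$ and its length is within $\e_0\sigma_j^2$ of $t\sigma_j^2$. Let $\mathcal{G}_j$ be a small uniform neighborhood of the path of $w$. If the step succeeds, then $W$ on $G_j \cup I_j$ is a rescaled $\e_1$-perturbation of $w$.

We check \eqref{state} for the next step. The points $\pm m_j^\pm+ip_j^\pm/8$ and $\pm m_{j-1}^\pm+ip_{j-1}^\pm/8$ are at hyperbolic distance at most $C(A)$ in $\Hp$. Apply Koebe's theorem to the new map $f$, first in $\Hp$ and then in the disks with diameters $\pm E_{j-1}^\pm$. This transfers \eqref{forget} to the values and derivatives of the new maps $\phi^\pm$ at $0$, with a constant depending only on $A$. The two values have opposite signs, so each is bounded by their difference. Thus \eqref{state} holds for some $\sigma_{j-1} \approx \sigma_j$, if $C_2$ was chosen large enough in terms of $A$.

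Property (i) holds by construction. By \eqref{total}, successful steps occupy total time at most $1/16$ and have total oscillation at most $1$. After $I_1$ we have $X^0_u \geq \nu_1(G_1 \cup I_1) \geq 1/2A$. For small $\e_0$, \eqref{height} then gives $X^0_u \geq 1/4A$ on $I_1$, which proves (ii). Finally, $\sigma_1 \approx 1$, because $|f'| \geq 1$ on the unwelded part of $\R$. So each quantity in (iii) is a ratio of bounded positive integers.
\end{proof}

\section{Matching two Brownian motions} \label{matching}

We prove Theorem \ref{prob} by induction on $n$. All constants will be independent of $n$, and they are chosen to work also when the roles of $W$ and $W'$ are exchanged. They are fixed in the following order.
\begin{enumerate}[(a)]
\item Let $\zeta=10^{-5}$. Call $I$ \ti{very calm} if the oscillation on $I$ is at most $C_1\sqrt{|I|}/8$, and choose $C_1 \geq 8$ so that this has probability at least $1-\zeta/4$.
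\item Take $\delta$ and $L_0$ from Proposition \ref{peierls}. Then take $p>0$ small, and then $L$ and $M$ large. These determine $A$ in Lemma \ref{clean}.
\item Apply Lemma \ref{control}, with $8A^2$ in place of $A$, to obtain $c$ and $\cR$. Set $C_*=\log(8/c)$ and $\eta=\min\{c,\zeta\}/10$.
\item Let $\cR_1$ consist of the elements of $\cR \cup \{1,2,4,8\}$ and their reciprocals. Let $\cR_2$ be the set of products of two elements of $\cR_1$, and let $\Lambda = \max(\cR_2 \cup \{2^{20}\})$.
\item Let $K$ be a large integer. We may assume that $\e=K^{-10}$. Choose $B_0$ so that a domino with ratios in $[1/\Lambda,\Lambda]$ lies in $\M_0$ with probability at least $1-\e^2$. Finally, take $B$ large.
\end{enumerate}

Assume that the conclusion of Theorem \ref{prob} holds for $n$. We say that a domino \ti{fails} if it is not in $\M_n$. An interval is \ti{fresh} if its path is Brownian and independent of whatever has been conditioned on.

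\subsection{A hierarchy of intervals for $W$}

Two adjacent intervals for $W$ are \ti{typical} if, given $W$, the probability that they form a failing domino with two fresh intervals for $W'$, summed over all ratios in $\cR_2$ for the latter, is at most $\eta^2$. By Markov's inequality, two fixed intervals with ratio in $[1/\Lambda,\Lambda]$ are typical with probability at least $1-\#\cR_2 \cdot \e/\eta^2$.

The \ti{gate} $G(S)$ of a site $S$ is its middle quarter. The \ti{candidates} of $S$ are four sites of length $2^{-10}|S|$, namely the first two in the second eighth of $S$ and the first two in the seventh eighth. The interval between $G(S)$ and the gate of a candidate is a \ti{margin}. We divide each margin into $2K+1$ \ti{parts}, with relative lengths
$$2^{-2},2^{-3},\ldots,2^{-K-1},2^{-K},2^{-K-1},\ldots,2^{-3},2^{-2}.$$
We call $S$ \ti{sound} if the following hold for each candidate.
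\begin{itemize}
\item In the sequence (gate, margin, gate), and in the same sequence with the margin replaced by its parts, all intervals are $B_0$-tame and any two adjacent ones are typical.
\item The candidate satisfies the definition of a clean site if we ignore the defects whose top is longer than the candidate.
\end{itemize}

Soundness depends only on the path on $S$. The first condition fails with probability $\lesssim K\e$. The second holds almost surely for all sufficiently large $L$ and $M$, by the positivity and continuity of $X^s_u$ for $s<u$. So we can arrange that a site is sound with probability at least $1-p/2$. If $S$ is clean and sound, then its candidates are clean: an ignored defect would contain a site in $S$ of length $2^{-10}|S|$.

Call $S$ \ti{fertile} if it is the root of an infinite binary tree of sound sites, in which the offspring $R^-$ and $R^+$ of each site $R$ are a left and a right candidate of $R$. If $q_k$ is the probability that there is no such tree of depth $k$, then $q_{k+1} \leq p/2+2q_k^2$. Hence $S$ is fertile with probability at least $1-p$, and this also depends only on the path on $S$. A site is \ti{good} if it is clean and fertile. For each good site $S$, fix good candidates $S^-$ and $S^+$ on the left and right.

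A \ti{couple} consists of two good sites $S<\tilde S$ of equal length. Its \ti{width} is the number of sites of that length from $S$ to $\tilde S$, inclusive. Its \ti{module} is the interval between $G(S)$ and $G(\tilde S)$. Its \ti{children} are the couples formed by consecutive good sites of length $2^{-10}|S|$, going from $S^+$ to $\tilde S^-$.

Fix two disjoint intervals in $[0,1]$ whose lengths, and whose distances from $\{0,1\}$, are at least $1/8\Lambda$. Let $\rho$ be the largest power of two with $\rho \leq K^{-1/2}$. If possible, choose a good site of length $\rho$ in each interval, and call this couple the \ti{root}. A descendant of the root is \ti{close} if its width is at most $4$, and \ti{wide} otherwise. By convention, the root itself is close.

Let $(S,\tilde S)$ be close. Its module begins and ends with a margin. Removing the outer $2K$ parts of both margins leaves its \ti{core}. List the children of the couple, replace each wide one by its own children, and repeat. If this terminates, then the gates $G_1,\ldots,G_N$ of all the sites encountered divide the core into
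\begin{equation} \label{core}
I_0,\ G_1,\ I_1,\ \ldots,\ G_N,\ I_N.
\end{equation}
Here $I_0$ and $I_N$ are the remaining parts of the two margins. Each other $I_j$ is either a margin or the module of a close couple, which we call a \ti{successor} of $(S,\tilde S)$.

\begin{lemma} \label{afford}
With probability at least $1-Ce^{-c'\sqrt K}$, where $C$ and $c'>0$ do not depend on $K$ or $n$, the following holds. The root exists, the procedure above always terminates, and
\begin{equation} \label{budget}
\sum_{\mathcal{F}} (C_*N-K/5)<0
\end{equation}
for every finite subtree $\mathcal{F}$ of the tree of close couples that contains the root.
\end{lemma}

\begin{proof}
Call a site \ti{bad} if neither of its two halves is good, and \ti{barren} if neither is fertile. A bad site is barren, or has $\omega>M/2$, or is within distance $100$ of a defect with at least $L$ sites.

Among the halves of any $k$ sites, at least $k$ are minimal under inclusion, because each of the $k$ sites is a branching of the tree spanned by these minimal halves. The minimal halves are disjoint, so the $k$ sites are all barren with probability at most $p^k$. If $p$ is small, a union bound shows that, with probability at least $1-e^{-N}$, at most $\delta N/3$ sites of any animal with $N$ sites are barren. If $M$ is large, Lemma \ref{gauss} gives the same conclusion for the sites with $\omega>M/2$. Combining this with Proposition \ref{peierls}, we see that outside an event of the stated probability, every animal with $\gtrsim \sqrt K$ sites has a fraction at least $\delta/3$ that are not bad.

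If there is no root, then there is a row of $\gtrsim \sqrt K$ bad sites, which can be joined to $[0,1]$ by $\lesssim \log K$ sites. This is impossible for large $K$.

Between the two sites of a wide couple of width $w$, there are at least $w/6$ pairs of siblings. Their parents are bad, and different couples give different parents. Given $\mathcal{F}$, form an animal from all sites of length at least $\rho$, one site from each couple in $\mathcal{F}$, and these bad parents for all wide couples encountered in the cores of $\mathcal{F}$. This animal has $\lesssim \sqrt K+\#\mathcal{F}$ sites that are not bad. If it has $k$ bad sites, then $\sum_{\mathcal{F}} N \lesssim \sqrt K+\#\mathcal{F}+k$. So a failure of \eqref{budget} forces $k \gtrsim K \cdot \#\mathcal{F}$, which is again impossible. If the procedure did not terminate for some couple, the same construction would give animals with $\mathcal{F}$ fixed and $k$ arbitrarily large.
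\end{proof}

\subsection{Finding a partner for the root}

The next lemma says that, on the event just described, the module of the root can be matched with most Brownian paths. It does not matter how atypical the path on the module is.

\begin{lemma} \label{supply}
Fix $W$ in the event of Lemma \ref{afford}, with root $(S,\tilde S)$. Pair $G(S)$, the module, and $G(\tilde S)$ with three consecutive fresh intervals for $W'$ of equal length. With probability at least $1-5\zeta$, this chain is $n$-linked.
\end{lemma}

\begin{proof}
We prescribe all the expansions on the side of $W$. A module is marked. It is divided into five intervals: the two outermost parts at each end, and a marked middle interval. The middle interval is divided in the same way, and after $K$ such divisions we reach the core. The core is divided as in \eqref{core}, with the modules marked. We stop at the modules of the $n$th generation of successors. Any two unmarked intervals that become adjacent in this process are typical.

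Let us check the geometry of these divisions. Any two adjacent intervals in \eqref{core} lie in $9R$, and have length at least $2^{-20}|R|$, for some clean site $R$. If $b$ is the right endpoint of the core, then by Lemma \ref{clean} their $\nu_b$-measures have ratio at most $A$. For a couple other than the root, the entire core lies in $9R$, where $R$ is the first site of the couple. So the measures of $I_0$, $G_1$, $G_N$, $I_N$, and the core are all within a factor $A$ of $\sqrt{|R|}$. In this case, we take $p_j^\pm$ proportional to $\nu_b^\pm(G_j)$.

For the root, \eqref{budget} gives $N<K$. So all the measures in its core are comparable to $1$, with constants depending on $K$. In this case, we take $p_j^\pm$ proportional to $2^{-\min\{j,N+1-j\}}$. In both cases the $p_j^\pm$ are admissible in Lemma \ref{control}. By \eqref{mono}, \eqref{total}, and Lemma \ref{tame}, the cores and all other marked intervals are tame, with a constant that does not depend on the generation or on $B$.

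Let $x$ be an unmarked interval. A path is \ti{ready} for $x$ if it is $B_0$-tame and has the following property. Suppose that the partner of $x$ has this path, and that an unmarked neighbor of $x$ is given a fresh partner, with any ratio in $\cR_2$. Then the resulting domino fails with probability at most $\eta$. By typicality and Markov's inequality, a Brownian path is ready with probability at least $1-3\eta$.

For each marked $I$, we now define when a partner $I'$ \ti{succeeds}. Success will imply that $I'$ is calm and that $(I,I')$ has the prescribed expansions, with no failing unmarked domino. This includes the dominoes formed with the two neighbors of the pair. Let $s(I)$ be the infimum of the probability that a fresh $I'$ succeeds, over all ready paths for these neighbors and all ratios in $\cR_1$ between them and $I'$.

\smallskip
\ti{Last generation.} Here $I'$ succeeds if it is calm and $B_0$-tame. So $s(I) \geq 1-\zeta$.

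\smallskip
\ti{Cores.} Rescale $I'$ to $[0,1]$ and use Lemma \ref{control} for $W'$ to choose partners $I_j'$ and $G_j'$. We say that $I'$ succeeds if each $G_j'$ has a ready path in $\mathcal{G}_j$, each marked $I_j'$ succeeds, and each unmarked $I_j'$ is very calm and lies in no failing domino. Exposing the paths in the order $G_N',I_N',\ldots,G_1',I_1',I_0'$ gives
\begin{equation} \label{corecost}
s(I) \geq \frac12\prod_{j=1}^N \frac c2\, s(I_j),
\end{equation}
where we put $s(I_j)=1/2$ if $I_j$ is unmarked.

A successful $I'$ is calm. By Lemma \ref{control}(ii) and Lemma \ref{tame}, it is tame with a constant that does not depend on the tameness constants of the marked $I_j'$. Consequently, all successful partners are tame with a single constant, independent of the generation and of $B$. Tameness and \eqref{mono} give
$$\nu_1'(I_{j-1}') \gtrsim \nu_1'(G_j') \gtrsim \nu_1'(I_j'),$$
and we also have $\nu_1'(I_0') \lesssim 1$ and $\nu_1'(I_N') \approx 1$. Together with Lemma \ref{control}(i), this shows that $\nu_1'(G_j') \approx \nu_1'(I_j') \approx p_j$ and $\nu_1'(I_0') \approx 1$. So we have a $B$-expansion when $B$ is large.

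\smallskip
\ti{Divisions into five.} Let $s$ be the success probability for the middle interval of $I$. Cut $I'$ into eight equal pieces. We make two attempts: the three inner intervals of $I$ are paired either with pieces $2,3,4$ or with pieces $5,6,7$, and the two outer ones are paired with what remains on each side. An attempt works if the middle partner succeeds, its two neighbors are ready, the four unmarked partners are very calm, and the four outer dominoes do not fail. We say that $I'$ succeeds if either attempt works. It is then calm, since $8^{-1/2}+4/8<1$, and we have a $B$-expansion by Lemma \ref{tame}(ii).

For $i=1,2$, let $E_i$ be the event that the requirements on the three inner partners hold in attempt $i$. These events are independent and have the same probability $q \geq (1-\zeta)s$. Given $E_i$, the attempt works with probability at least $1-4\eta-\zeta/2 \geq 1-\zeta$. Therefore,
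$$s(I) \geq 2q-q^2-2\zeta q \geq \min\{1-2\zeta,\ (1-\zeta)^2s(2-s)\}.$$
The right side is at least $1.4s$ for $s \leq 1/2$, and boundedly many iterations take $1/2$ above $1-4\zeta$. So for large $K$,
\begin{equation} \label{gain}
s(\text{module}) \geq \min\{1-4\zeta,\ e^{K/5}s(\text{core})\}.
\end{equation}

\smallskip
For each close couple, let $V=\log^+\big((1-4\zeta)/s(\text{module})\big)$. This vanishes in the last generation, and \eqref{corecost} and \eqref{gain} give
$$V \leq \max\Big\{0,\ C_*N-K/5+\sum_{\text{successors}}V\Big\}.$$
Suppose that $V>0$ at the root. Summing this inequality over the couples that are joined to the root through couples with $V>0$ contradicts \eqref{budget}. So the module of the root has $s \geq 1-4\zeta$. The partners of its two neighbors are ready with probability at least $1-6\eta$, and the lemma follows.
\end{proof}

\subsection{The induction step}

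We will use an elementary observation. Suppose that the length of an interval is between $4/\Lambda$ and $K$ times that of each of its two neighbors. Then it can be cut into exactly $K$ rational pieces so that all adjacent ratios, including those with the neighbors, lie in $[1/\Lambda,\Lambda]$. Indeed, the lengths can grow geometrically from both ends, and any surplus pieces can be used by letting them shrink and grow again in the middle.

\begin{proof}[\textbf{Proof of Theorem \ref{prob}}]
Fix a domino with ratios in $[1/\Lambda,\Lambda]$, and subdivide both of its pairs. Disjoint dominoes of the resulting chain are independent. So, outside an event of probability $(1+4m^2)\e^2$, our domino lies in $\M_0$ and the failures in the subdivided chain are confined to two consecutive dominoes. If there is no failure between the anchors, then the stretch between them is a filling. Otherwise, by the definition of anchors, the failures are more than $40$ pairs away from both anchors.

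Fix a possible position of the first failure. Number the pairs $(x_i,y_i)$ so that it consists of pairs $0$ and $1$, and let $F$ be the event that this domino fails. It suffices to prove that
\begin{equation} \label{repair}
\Pb\big(F, \text{ and there is no $n$-linked chain from } (x_{-20},y_{-20}) \text{ to } (x_{20},y_{20})\big) \leq 12\zeta\e,
\end{equation}
where only chains with at most $4K$ pairs are counted. Indeed, inserting such a chain gives a filling, and $(1+4m^2)\e^2+24m\zeta\e \leq \e$.

Let $q'$ be the conditional probability, given the paths on $y_0$ and $y_1$, that a domino fails in the chain pairing $x_{-12},\ldots,x_{-9}$ with $y_{-1},\ldots,y_2$. Define $q$ in the same way with the roles exchanged. Then $q$ and $q'$ are independent and have means at most $3\e$. So they both exceed $\eta$ with probability at most $9\e^2/\eta^2$. By symmetry, we consider the event $F \cap \{q' \leq \eta\}$.

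Rescale $x_{-3} \cup \cdots \cup x_4$ to $[0,1]$, and apply Lemma \ref{afford} to find a root $(S,\tilde S)$ with $S \subset x_{-2}$ and $\tilde S \subset x_3$. Its module $I$ contains $x_0$ and $x_1$. Choose $j \in \{8,11\}$ so that $y_j$, $y_{j+1}$, and $y_{j+2}$ have equal length. Consider the chain
$$\begin{array}{ccccccc}
x_{-20} & * & x_{-12},\ldots,x_{-9} & * & G(S),\ I,\ G(\tilde S) & * & x_{20} \\
y_{-20} & * & y_{-1},\ldots,y_{2} & * & y_j,\ y_{j+1},\ y_{j+2} & * & y_{20}
\end{array}$$
in which each gap $*$ is cut into $K$ pieces, as described above. There are three ways in which it might not be $n$-linked.

First, a domino containing a piece of a gap might fail. Allowing for all choices of $S$ and $\tilde S$, there are $\lesssim K^2$ such dominoes. Each is independent of $F$, so this contributes $\lesssim K^2\e^2$. Second, a domino containing $y_0$ or $y_1$ might fail. The event $F$ depends only on the paths on $x_0,x_1,y_0,y_1$, so this contributes at most $\eta\Pb(F)$. Third, the three pairs around $I$ might not form an $n$-linked chain. As $y_j,y_{j+1},y_{j+2}$ are fresh given $W$, $y_0$, and $y_1$, Lemma \ref{supply} shows that this contributes at most $5\zeta\Pb(F)$.

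Since $\Pb(F) \leq \e$, the probability in \eqref{repair} is at most
$$9\e^2/\eta^2 + 2\big(Ce^{-c'\sqrt K}+CK^2\e^2+\eta\e+5\zeta\e\big).$$
Recalling that $\e=K^{-10}$ and $\eta \leq \zeta/10$, we see that this is at most $12\zeta\e$ for large $K$.
\end{proof}

\section{Quasiconformal maps between SLE curves} \label{maps}

We first combine Theorems \ref{det} and \ref{prob} in a form that refers only to null sets.

\begin{lemma} \label{null}
Consider random periodic driving functions and a random periodic chain, with a fixed number of pairs per period and with ratios in $[1/2,2]$. Suppose that for each domino, given its ratios, the law of its four paths is absolutely continuous with respect to that of independent Brownian paths with variances $\kappa,\kappa,\kappa',\kappa'$. Then, almost surely, a quasisymmetric time change follows the chain.
\end{lemma}

\begin{proof}
Let $\e'>0$. By absolute continuity, if $\e$ is small in Theorem \ref{prob}, then for each $n$ all the dominoes lie in $\M_n$ with probability at least $1-\e'$. By Fatou's lemma, this happens for infinitely many $n$ with probability at least $1-\e'$. Now apply Theorem \ref{det}, and let $\e' \to 0$.
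\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{arcs}}]
Extend $h$ to a map between slightly larger rational intervals, and approximate it by a diffeomorphism with equal derivatives at the two ends. Repeat the driving functions on these larger intervals periodically. Take a fine uniform partition of the first interval, and a rational approximation to its image. This gives a periodic chain that satisfies the hypotheses of Lemma \ref{null}. There are only countably many such chains. So, almost surely, every $h$ is approximated by a quasisymmetric time change $\theta$, defined on a neighborhood of $[a,b]$.

In the uniformizing coordinates at times $T$ and $T'$ just after this neighborhood and its image, $\theta$ induces a quasisymmetric map between intervals of $\R$ for each side of the curve. Each of these extends to a quasiconformal map of $\Hp$ \cite{BA}. Restrict the extensions to thin neighborhoods of the intervals and pull them back. We obtain an embedding $f$ of a neighborhood of $\gamma[a,b]$ that is quasiconformal off $\gamma$ and satisfies $f \circ \gamma = \gamma' \circ \theta$. By removability, $f$ is quasiconformal. Its restriction to a compact set then extends to a quasiconformal map of $\hat{\C}$ \cite[Theorem II.8.1]{LV}.
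\end{proof}

To treat a loop, we describe it by a periodic driving function that is assembled from two chordal pieces.

\begin{proof}[\textbf{Proof of Theorem \ref{loops}}]
Choose two roots according to $\mu_\kappa(d\gamma)\,m_\gamma(dx_1)\,m_\gamma(dx_2)$. Only null sets matter, so we may pass to an equivalent probability measure and restrict to countably many events.

For $i=1,2$, remove the arc of a small rational content that begins at $x_i$. Map the complement onto $\Hp$, sending the tip to $0$ and $x_i$ to $\infty$, with a normalization that depends only on the arc. We call this \ti{chart $i$}. By Section \ref{loopfacts}, the rest of the loop has a Brownian driving function $W^i$ in chart $i$. Choose a point $y_1$ after the second arc and before $x_1$ that has a rational time in chart $1$. Choose $y_2$ symmetrically.

Going around the loop indefinitely in both directions, we concatenate $W^1$ from $y_2$ to $y_1$ with $W^2$ from $y_1$ to $y_2$. At the time $t_0$ of a switch, the old and new uniformizing coordinates, centered at the tip, are related by a map $\psi$ that is conformal near $0$ and real on $\R$ there. We apply a Brownian rescaling to the new piece so that $\psi'(0)=1$. The result is a simple periodic driving function $W$, whose time axis covers $\gamma$.

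We claim that $\nu_T^\pm$ is locally comparable to the harmonic measure on the corresponding side of $\gamma$. Away from the switches, we can take $T$ in the same piece, and the claim follows by Schwarz reflection. At a switch, take $T$ slightly larger than $t_0$, and let $g=g_{t_0,T}$. A time $s<t_0$ with $X^s_{t_0}=x$ has position $g(x)$ for $W$, whereas its position in the new chart is $g(\psi(x))$. So it suffices to show that $g'(\psi(x)) \approx g'(x)$ as $x \downarrow 0$. Since $\log g'(x) = -\int_{t_0}^T 2(X^{t_0,x}_u)^{-2}\,du$ and $\psi(x)=x+O(x^2)$, we have
$$\Big|\log\frac{g'(\psi(x))}{g'(x)}\Big| \lesssim x^2\int_{t_0}^T (X_u^{t_0,x/2})^{-3}\,du.$$
For Brownian motion, the law of $x\int_0^\infty (X^{0,x}_u)^{-3}\,du$ does not depend on $x$. By Lamperti's representation \cite[Chapter XI]{RY}, it is the integral of the exponential of a Brownian motion with negative drift, so it has a finite moment of some positive order. By the Borel--Cantelli lemma and monotonicity in $x$, the right side above is almost surely $O(x^{1/2})$. The claim follows once we know that $W$ is absolutely continuous with respect to Brownian motion just after $t_0$.

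To verify this at $y_1$, condition on the loop from $x_1$ to $y_1$ and on $x_2$. These determine $\psi$, as well as the time of $y_1$ in chart $2$. Until the loop returns to $x_1$, its continuation in chart $2$ is the image under $\psi$ of an independent chordal $\SLE_\kappa$. The driving function of this image is a Brownian motion with variance $\kappa$ and a continuous adapted drift \cite[Section 5]{LSW}. By Girsanov's theorem, its conditional law on a compact interval that ends before the return is absolutely continuous. The situation at $y_2$ is symmetric.

Now partition each piece of $W$ as follows. The first interval after the switch has rational length in the time units of the preceding chart. All further division points are rational in the chart of the piece itself. We require the first three intervals to end before the next root. Then the two intervals at the switch have a fixed rational ratio, and the next two ratios are known at the time of the switch. All other adjacent intervals have fixed endpoints in a single chart. Thus, given their ratio, the paths on any two adjacent intervals have an absolutely continuous law.

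Carry out the same construction for $\gamma'$. There are countably many choices of rational data, and Lemma \ref{null} applies to each one, on the event that it defines a chain with ratios in $[1/2,2]$. As in the previous proof, any orientation-preserving homeomorphism $\gamma \to \gamma'$ can be approximated by one that is smooth in the two time coordinates, and then by such a chain. The resulting time change descends to a nearby homeomorphism $\theta \colon \gamma \to \gamma'$. By the claim, $\theta$ is quasisymmetric in the conformal parametrizations of both complementary domains. It therefore extends quasiconformally to each of them \cite{BA}. By removability, the extension is a quasiconformal map of $\hat{\C}$.

Finally, by Fubini's theorem, there is a loop $\Gamma$ that is equivalent to $\mu_2$-almost every loop. Taking $\kappa'=2$, we see that for every $\kappa \in (0,4)$ it is equivalent to $\mu_\kappa$-almost every loop.
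\end{proof}

\section{Some remaining questions} \label{questions}

Our argument repeatedly uses the freedom to move a point where a match has failed. An endpoint does not have this freedom. Matching the endpoints of two chordal traces requires aligning two random sequences of scales, which resembles the rough isometry problem solved in \cite{BS}.

\begin{question}
Are two independent chordal $\SLE_\kappa$ traces with $\kappa<4$, including their endpoints, almost surely quasiconformally equivalent?
\end{question}

Quasiconformal maps of $\hat{\C}$ preserve the class of H\"older domains, and the uniformizing maps for $\SLE_4$ are not H\"older continuous \cite{KMS}. So the critical case has to be considered separately.

\begin{question}
Are two independent $\SLE_4$ loops almost surely quasiconformally equivalent?
\end{question}

\begin{question}
Is there a geometric characterization of the quasiconformal images of $\Gamma$, analogous to the characterization of quasi-circles by linear connectivity?
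\end{question}

\begin{thebibliography}{ACSW}

\bibitem[ACSW]{ACSW} M. Ang, G. Cai, X. Sun, and B. Wu, \ti{SLE loop measure and Liouville quantum gravity}, arXiv:2409.16547.

\bibitem[BS]{BS} R. Basu and A. Sly, \ti{Lipschitz embeddings of random sequences}, Probab. Theory Related Fields \textbf{159} (2014), 721--775.

\bibitem[Bef]{Bef} V. Beffara, \ti{The dimension of the SLE curves}, Ann. Probab. \textbf{36} (2008), 1421--1452.

\bibitem[BA]{BA} A. Beurling and L. Ahlfors, \ti{The boundary correspondence under quasiconformal mappings}, Acta Math. \textbf{96} (1956), 125--142.

\bibitem[CLM]{CLM} G. Cai, W.-B. Li, and T. Mesikepp, \ti{Quasisymmetric geometry of low-dimensional random spaces}, arXiv:2412.06366.

\bibitem[JS]{JS} P. Jones and S. Smirnov, \ti{Removability theorems for Sobolev functions and quasiconformal maps}, Ark. Mat. \textbf{38} (2000), 263--279.

\bibitem[KMS]{KMS} K. Kavvadias, J. Miller, and L. Schoug, \ti{Regularity of the $\SLE_4$ uniformizing map and the $\SLE_8$ trace}, arXiv:2107.03365.

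\bibitem[Kin]{Kin} K. Kinneberg, \ti{Conformal dimension and boundaries of planar domains}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6511--6536.

\bibitem[Law]{Law} G. Lawler, \ti{Conformally invariant processes in the plane}, Amer. Math. Soc., Providence, 2005.

\bibitem[LSW]{LSW} G. Lawler, O. Schramm, and W. Werner, \ti{Conformal restriction: the chordal case}, J. Amer. Math. Soc. \textbf{16} (2003), 917--955.

\bibitem[LV]{LV} O. Lehto and K. Virtanen, \ti{Quasiconformal mappings in the plane}, 2nd ed., Springer, 1973.

\bibitem[MT]{MT} J. Miller and Y. Tian, \ti{Quasisymmetric rigidity of the Brownian sphere}, arXiv:2606.10973.

\bibitem[RY]{RY} D. Revuz and M. Yor, \ti{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.

\bibitem[RS]{RS} S. Rohde and O. Schramm, \ti{Basic properties of SLE}, Ann. of Math. (2) \textbf{161} (2005), 883--924.

\bibitem[Wer]{Wer} W. Werner, \ti{The conformally invariant measure on self-avoiding loops}, J. Amer. Math. Soc. \textbf{21} (2008), 137--169.

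\bibitem[Yea]{Yea} S. Yearwood, \ti{The topology of $\SLE_\kappa$ is random for $\kappa>4$}, Electron. J. Probab. \textbf{27} (2022), 1--14.

\bibitem[Zha]{Zha} D. Zhan, \ti{SLE loop measures}, Probab. Theory Related Fields \textbf{179} (2021), 345--406.

\end{thebibliography}

\end{document}
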